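\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\adeg}{\widetilde{\deg}}
\newcommand{\bdeg}{\widetilde{\mathrm{bdeg}}}
\newcommand{\pmone}{\{-1,1\}}
\newcommand{\Dom}{\mathrm{Dom}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\Exp}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{openq}[theorem]{Open question}

\title{Approximate Degree Composition for Partial Functions}
\author{Claude}
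\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chakraborty, Kayal, Mittal, Paraashar and Saurabh proved that approximate degree composes, up to polylogarithmic factors, for broad classes of recursive functions. Pednekar and Podder have since proved that it composes, up to a constant factor, for all total functions. We go beyond these theorems in three directions.
\begin{itemize}
\item For all \emph{partial} Boolean functions, bounded approximate degree satisfies $\bdeg(f\circ g)=\Theta(\bdeg(f)\,\bdeg(g))$.
\item For total functions and \emph{every} error $\varepsilon\le 1/3$, we determine $\adeg_\varepsilon(f\circ g)$ up to an absolute constant factor.
\item For every $n$-bit function $f$ and every \emph{two-party} function $G$ whose approximate $\gamma_2$ norm is at least a fixed power of $\log (4n)$, the logarithm of this norm is multiplied by $\Omega(\bdeg(f))$ on passing from $G$ to $f\circ G$.
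\end{itemize}
The lower bounds come from one pair of hard distributions for the inner function, found by convex separation. If no such pair existed, duality would give three holomorphic functions with positive real part, and an explicit ratio of them would approximate the inner function too cheaply.
\end{abstract}

\section{Introduction}

A real polynomial can represent a Boolean function $f$ with values in $\pmone$ in several ways. Three resulting measures concern us:
\begin{itemize}
\item the \emph{degree} $\deg(f)$, where the polynomial has to equal $f$;
\item the \emph{approximate degree} $\adeg_\varepsilon(f)$, where it may differ from $f$ by $\varepsilon$ at each input (we write $\adeg=\adeg_{1/3}$);
\item the \emph{bounded approximate degree} $\bdeg(f)$ of a partial function, where it has to be close to $f$ on the domain of $f$ and to lie in $[-1,1]$ on all inputs.
\end{itemize}
For total functions, $\bdeg$ and $\adeg$ agree up to a constant factor. The acceptance probability of a quantum query algorithm is a bounded polynomial \cite{BBCMW01}, so $\bdeg$ is the measure behind the polynomial method for promise problems such as the collision problem \cite{AS04}. See \cite{BT22} for a survey.

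The composition $f\circ g$ applies the \emph{inner} function $g$ to $n$ disjoint blocks and feeds the results to the \emph{outer} function $f$. For total functions, Sherstov \cite{She13b} proved that $\adeg(f\circ g)=O(\adeg(f)\,\adeg(g))$. A matching lower bound, in some cases up to polylogarithmic factors, was then established in growing generality:
\begin{itemize}
\item for outer functions of linear approximate degree \cite{She12}, and for the two-level AND-OR tree \cite{She13a,BT13};
\item for symmetric outer functions \cite{BBGK18}, and for outer functions whose approximate degree is controlled by block sensitivity \cite{CKMPSS23} or by the subcube stifling number \cite{CMR26};
\item for recursive functions $h^t$ of depth $t=\Omega(\log\log n)$, as outer functions, and as inner functions when $h$ has constant arity and is neither AND nor OR \cite{CKMPS24};
\item finally, for all total $f$ and $g$, with only a constant loss, by Pednekar and Podder \cite{PP26}.
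\end{itemize}

The last result is the closest to ours. Its general construction is for total inner functions. One family of partial inner functions, the promise thresholds, is treated separately in \cite{PP26}. Promises can change the answer to a composition question: quantum query complexity composes for partial functions \cite{LMRSS11}, while randomized query complexity does not \cite{BB20}. They also obstruct the upper bound. As explained in \cite{BBGK18}, Sherstov's robust polynomials can be very large when an inner promise is violated, and the standard way around this costs a logarithmic factor.

Less is known in communication complexity. There the role of approximate degree is played by $\ln\Gamma(G)$, where $\Gamma(G)$ is the approximate $\gamma_2$ norm of the two-party function $G$. Lower bounds on $\Gamma(f\circ G)$ for an arbitrary $f$ are known when $G$ has special structure or small discrepancy \cite{She11,SZ09,LZ10}. For an arbitrary $G$, Ben-David, Bouland, Garg and Kothari \cite{BBGK18} proved a composition theorem for symmetric $f$, with $\adeg(f)^{1-o(1)}$ in place of $\adeg(f)$. So we ask:
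\begin{quote}
\centering\emph{Does the composition theorem survive promises, small error, and the passage to communication?}
\end{quote}

\subsection{Our Results}

All implied constants in this paper are absolute. Our main result removes every assumption on the two functions.

\begin{theorem}\label{th:main}
For all non-constant partial Boolean functions $f$ and $g$,
\[\bdeg(f\circ g)=\Theta\big(\bdeg(f)\,\bdeg(g)\big).\]
More generally, if $g_1,\dots,g_n$ are non-constant partial functions, then $\bdeg(f\circ(g_1,\dots,g_n))$ is $\Omega(\bdeg(f)\min_i\bdeg(g_i))$ and $O(\bdeg(f)\max_i\bdeg(g_i))$.
\end{theorem}

For total $f$ and $g$, the lower bound is the theorem of \cite{PP26}, which in turn contains the main theorem of \cite{CKMPS24}. To our knowledge both bounds are new for general partial inner functions. For recursive functions we get an estimate whose constants do not depend on the depth. (For total $h$ it follows in the same way from \cite{She13b,PP26}.)

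\begin{corollary}\label{cor:rec}
For every non-constant partial function $h$ there is a number $\beta_h$ such that $\bdeg(h^t)=\Theta(\beta_h^{\,t})$ for all $t\ge1$.
\end{corollary}

For total functions we determine the dependence on the error.

\begin{theorem}\label{th:error}
Let $f$ and $g$ be non-constant total functions, and let $0<\varepsilon\le1/3$. Then
\[\adeg_\varepsilon(f\circ g)=\Theta\big(\adeg_\varepsilon(f)\,\adeg_\delta(g)\big),\qquad\text{where }\delta=\min\{1/3,\ \varepsilon^{1/\deg(f)}\}.\]
\end{theorem}

Thus the outer function bears the whole cost of a small error until $\varepsilon$ reaches $3^{-\deg(f)}$, and the inner function bears it from then on. Our third theorem concerns communication.

\begin{theorem}\label{th:gamma}
There is a constant $C$ with the following property. Let $f$ be a non-constant partial function on $n$ bits, and let $k=\bdeg(f)$. Let $G$ be a partial two-party function with $\Gamma(G)\ge(\ln(4n/k))^C$. Then
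\[\ln\Gamma(f\circ G)=\Omega\big(\bdeg(f)\,\ln\Gamma(G)\big).\]
If moreover $\Gamma(G)\ge 4n/k$, this bound is tight up to a constant factor.
\end{theorem}

By \cite{LS09}, the same lower bound holds for the quantum communication complexity of $f\circ G$ with shared entanglement. The theorem appears to be new even for total functions. The discrepancy theorem of Shi and Zhu, as generalized by Lee and Zhang \cite{SZ09,LZ10}, assumes that $G$ has discrepancy $O(k/n)$, which forces $\Gamma(G)=\Omega(n/k)$. We require only that $\Gamma(G)$ be polylogarithmic in $n/k$, and we assume nothing about discrepancy. Our theorem does not subsume the results of \cite{She11,LZ10} on structured gadgets of constant size.

The lower bounds in Theorems~\ref{th:main} and~\ref{th:error} rest on the following lemma. Theorem~\ref{th:gamma} rests on its analogue for matrices.

\begin{lemma}\label{lem:average}
There is a constant $C_1$ with the following property. Let $g_1,\dots,g_n$ be partial functions with $\bdeg(g_i)\ge d>0$, each taking both values. Then there are probability distributions $\nu^{(i)}_{1}$ and $\nu^{(i)}_{-1}$, supported on $g_i^{-1}(1)$ and $g_i^{-1}(-1)$ respectively, for which the following holds. Let $p(x_1,\dots,x_n)$ be a real polynomial of degree at most $D$ with $|p|\le1$ on all inputs. Let $P$ be the multilinear polynomial with
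\[P(z)=\Exp_{x_1\sim\nu^{(1)}_{z_1}}\cdots\Exp_{x_n\sim\nu^{(n)}_{z_n}}[p(x_1,\dots,x_n)]\qquad(z\in\pmone^n).\]
Then $|P(z)|\le e^{C_1D/d}$ for all $z\in\C^n$ with $\max_i|z_i|\le2$.
\end{lemma}

\subsection{Proof Ideas}

\emph{Averaging over the inner function.}
Sherstov \cite{She13a} converts an approximation of $f\circ g$ into one of $f$ by averaging each block over one of two distributions obtained from a dual witness of $g$. These distributions sometimes produce the wrong value of $g$. In \cite{CKMPS24} the mistakes are suppressed by a layer of majority gates. Pednekar and Podder \cite{PP26} avoid them altogether. They use a one-parameter family of distributions under which a polynomial of degree $k$ averages to a trigonometric polynomial of frequency at most $k$. They build the family from a dual witness of a total $g$ by a unitary evolution, and read the two distributions from its value and derivative at zero.

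We use families of the same kind, which we call \emph{orbits}. We evaluate them at a complex time, and we prove their existence without constructing them.

\medskip\noindent\emph{Proof idea of Lemma~\ref{lem:average}.}
Extend the two distributions to a complex line $\nu_z$. Suppose that each $\nu_z$ with $|z|\le2$ is the value of some orbit at imaginary time $O(1/d)$. Then the maximum principle gives the lemma. The values of orbits form a convex set, so if no pair of distributions works, there is a separating hyperplane. We identify it with three holomorphic functions of positive real part whose $j$th Taylor coefficients are polynomials of degree at most $j$ in the input of $g$.

A linear combination of these functions has the sign of $g$, but its magnitude can vary arbitrarily from one input to another. The key step is to divide it by the square of a sum of square roots. The quotient is bounded on all inputs, is bounded away from zero on the domain of $g$, and still has Taylor coefficients of low degree. Truncating it approximates $g$ with degree less than $d$. Inputs outside the promise need no special treatment.

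\medskip\noindent\emph{Proof idea of Theorems~\ref{th:main} and~\ref{th:error}.}
A polynomial bounded by $e^{O(D/d)}$ on the polydisc of radius $2$ is within $\varepsilon$ of one of degree $O(D/d+\log(1/\varepsilon))$ on the cube. This gives the main lower bounds. For the upper bound in Theorem~\ref{th:main}, we replace the sign function in Sherstov's approach by a smooth function, and approximate the resulting composition on the whole solid cube.

\medskip\noindent\emph{Proof idea of Theorem~\ref{th:gamma}.}
We replace the values of orbits by a ball in a complex interpolation norm. The same quotient works, but now its $\gamma_2$ norm has to be estimated. We show that this costs only a factor $O(\ln(4n/k))$, which explains the hypothesis on $G$.

\section{Notations and Preliminaries}

Boolean values are $\pm1$. We write $\ii=\sqrt{-1}$, $\T$ for the unit circle, and $\ip{\mu}{\varphi}=\sum_x\mu(x)\varphi(x)$, without conjugation. Square roots are principal.

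\begin{defi}[Partial functions and composition]
A partial function $g$ has a set of inputs $X\subseteq\pmone^m$, a domain $\Dom(g)\subseteq X$, and values in $\pmone$ on its domain. It is non-constant if it takes both values, and total if $\Dom(g)=X=\pmone^m$. An outer function $f$ always has input set $\pmone^n$. The function $f\circ(g_1,\dots,g_n)$ has input set $X_1\times\dots\times X_n$. It equals $f(g_1(x_1),\dots,g_n(x_n))$ wherever this expression is defined. We write $f\circ g$ if all $g_i$ equal $g$, and $h^t$ for the $t$-fold composition of $h$.
\end{defi}

The usual choice is $X=\pmone^m$. Allowing other sets $X$ covers, for example, encodings of larger alphabets.

\begin{defi}[Bounded approximate degree]
An \emph{approximant} of $g$ is a function $p\colon X\to[-1,1]$ with $g(x)p(x)\ge2/3$ on $\Dom(g)$. The least degree of a real polynomial that is an approximant of $g$ is denoted by $\bdeg(g)$.
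\end{defi}

\begin{fact}\label{fact:amp}
There is a univariate real polynomial $A$, of some fixed degree $C_0$, with the following property. If $p\colon X\to[-3,3]$ satisfies $gp\ge1/112$ on $\Dom(g)$, then $A(p)$ is an approximant of $g$.
\end{fact}

This follows from the Weierstrass approximation theorem. It shows in particular that $\bdeg(g)=\Theta(\adeg(g))$ for total $g$. We also need two classical estimates, and include their short proofs.

\begin{lemma}[Truncation]\label{lem:trunc}
Let $F(w)=\sum_jF_jw^j$ be holomorphic with $|F|\le\Lambda$ on $|w|<1$. For $0<r<1$ and every integer $N\ge1$,
\[\Big|F(r)-\sum_{j<N}(r^j-r^{2N-j})F_j\Big|\le\Lambda r^N.\]
\end{lemma}
\begin{proof}
The Poisson kernel $\pi_r(t)=\sum_{l\in\mathbb Z}r^{|l|}e^{\ii lt}$ is positive and has mean $1$. The expression inside the absolute value is
\[r^N\sum_{j\ge0}r^{|j-N|}F_j=\frac{r^N}{2\pi}\int_0^{2\pi}F(e^{\ii t})e^{-\ii Nt}\pi_r(t)\,dt,\]
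where we use the boundary values of $F$.
\end{proof}

\begin{lemma}[Bernstein--Walsh inequality]\label{lem:growth}
Let $p$ have degree at most $k$, with $|p|\le1$ on $[-1,1]^n$. If every coordinate of $y\in\C^n$ is within distance $\rho$ of $[-1,1]$, then $|p(y)|\le e^{k\sqrt{2\rho}}$.
\end{lemma}
\begin{proof}
Let $\lambda\ge0$ satisfy $\cosh\lambda=1+\rho$, so $\lambda\le\sqrt{2\rho}$, and put $r=e^{-\lambda}$. We have $|y_i-1|+|y_i+1|\le2\cosh\lambda$. So $y_i$ lies in the ellipse with semi-axes $\cosh\lambda$ and $\sinh\lambda$, that is, $y_i=(c_ir+\ol{c_i}/r)/2$ with $|c_i|\le1$. The function $w^kp\big(((c_iw+\ol{c_i}/w)/2)_i\big)$ is a polynomial in $w$ bounded by $1$ on $\T$. Apply the maximum principle at $w=r$.
\end{proof}

The next lemma turns a bound on the polydisc into a bound on the degree.

\begin{lemma}\label{lem:polydisc}
Let $P$ be a real polynomial with $|P(z)|\le\Lambda$ for all $z\in\C^n$ with $\max_i|z_i|\le2$.
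\begin{enumerate}
\item For every integer $N\ge1$, some real polynomial of degree less than $N$ is within $2^{-N}\Lambda$ of $P$ on $\pmone^n$.
\item If $P$ is an approximant of a non-constant partial function $f$, then $\ln\Lambda\ge c_1\bdeg(f)$, where $c_1\in(0,1]$ is an absolute constant.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, apply Lemma~\ref{lem:trunc} to $w\mapsto P(2wz)$ with $r=1/2$. The coefficient of $w^j$ is a polynomial in $z$ of degree at most $j$.

For the second part, take $N=\lceil\log_2(3\Lambda)\rceil$. Fact~\ref{fact:amp} gives $\bdeg(f)\le C_0\log_2(3\Lambda)$, so it suffices to show that $\Lambda\ge4/3$. Choose $z,z'$ with $f(z)=1$ and $f(z')=-1$, and let $u(\zeta)=P\big(\frac{z+z'}2+\zeta\frac{z-z'}2\big)$. The function $(u(\zeta)-u(-\zeta))/2$ is bounded by $\Lambda$ for $|\zeta|\le2$, vanishes at $0$, and is at least $2/3$ at $1$. The Schwarz lemma gives $2/3\le\Lambda/2$.
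\end{proof}

\section{Composition theorem for partial functions}\label{sec:main}

We first state the main technical lemma and deduce Theorem~\ref{th:main} from it. The lemma is proved in Section~\ref{sec:technical}.

Fix an input set $X\subseteq\pmone^m$. Let $V_k$ be the space of complex functions on $X$ that agree with a polynomial of degree at most $k$, and let $V_{-1}=\{0\}$. Thus $V_0$ consists of the constants and $V_m=\C^X$.

\begin{defi}[Orbits]
An \emph{orbit} on $X$ is a family $(\mu_w)_{w\in\T}$ of probability distributions on $X$ such that
\begin{equation}\label{eq:band}
\text{for all $k\ge0$ and $q\in V_k$, }\ \ip{\mu_w}{q}\ \text{ is a linear combination of }w^{-k},\dots,w^k.
\end{equation}
In particular each $\mu_w(x)$ is a Laurent polynomial in $w$, which defines $\mu_w\in\C^X$ for every $w\ne0$. For $0<r<1$, let $K_r(X)=\{\mu_r:\mu\text{ is an orbit on }X\}$.
\end{defi}

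Every $\kappa\in K_r(X)$ has $\ip{\kappa}{1}=1$. The set $K_r(X)$ is convex and compact, since the Laurent coefficients of orbits form a closed, bounded, convex set in finite dimension. It is closed under conjugation, since $w\mapsto\mu_{1/w}$ is an orbit and $\mu_{1/r}=\ol{\mu_r}$.

A \emph{pair for $g$} consists of probability distributions $\nu_1$ and $\nu_{-1}$ supported on $g^{-1}(1)$ and $g^{-1}(-1)$ respectively. Given a pair and $z\in\C$, we write
\[\nu_z=\frac{1+z}2\,\nu_1+\frac{1-z}2\,\nu_{-1}.\]

\begin{lemma}[Main technical lemma]\label{lem:technical}
Let $C_1=6C_0$. Let $g$ be non-constant with input set $X$, let $0<d\le\bdeg(g)$, and put $r=e^{-C_1/d}$. Then there is a pair for $g$ such that $\nu_z\in K_r(X)$ for all $|z|\le2$.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:average} and of the lower bound}

\begin{proof}[Proof of Lemma~\ref{lem:average}]
Take the pair given by Lemma~\ref{lem:technical} for each $g_i$. By multilinearity, $P(z)=\ip{\bigotimes_i\nu^{(i)}_{z_i}}{p}$ for all $z\in\C^n$. Fix $z$ with $\max_i|z_i|\le2$, and choose orbits $\mu^{(i)}$ with $\mu^{(i)}_r=\nu^{(i)}_{z_i}$. Put
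\[u(w)=w^D\,\big\langle\textstyle\bigotimes_i\mu^{(i)}_w,\ p\big\rangle.\]
Every monomial of $p$ is a product of monomials in the separate blocks, with degrees summing to at most $D$. So $u$ is a polynomial in $w$, by \eqref{eq:band}. For $w\in\T$, the inner product is an expectation of $p$, so $|u(w)|\le1$. By the maximum principle, $r^D|P(z)|=|u(r)|\le1$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{th:main}]
Let $p$ be an approximant of $f\circ(g_1,\dots,g_n)$ of least degree $D$, and let $d=\min_i\bdeg(g_i)$. Let $P$ be as in Lemma~\ref{lem:average}. On $\pmone^n$ it is an average of values of $p$, so $|P|\le1$ there. If $z\in\Dom(f)$, the average involves only inputs on which the composed function equals $f(z)$. Hence $P$ is an approximant of $f$. Lemma~\ref{lem:polydisc} gives $C_1D/d\ge c_1\bdeg(f)$.
\end{proof}

\subsection{Proof of the upper bound}

Fix an infinitely differentiable $s\colon[-1,1]\to[-1,1]$ with $s(t)=\operatorname{sign}(t)$ for $|t|\ge2/3$. The next lemma is a version of Sherstov's robustness theorem \cite{She13b} that also controls the inputs far from the Boolean cube.

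\begin{lemma}\label{lem:robust}
Let $p$ be a real polynomial of degree $k\ge1$ with $|p|\le1$ on $[-1,1]^n$. There is a real polynomial $\widetilde p$ of degree $O(k)$ such that
\[|\widetilde p(t)-p(s(t_1),\dots,s(t_n))|\le1/10\qquad\text{for all }t\in[-1,1]^n.\]
\end{lemma}
\begin{proof}
Expand $s=\sum_{j\ge0}b_jT_j$ in Chebyshev polynomials. Since $s(\cos\theta)$ is smooth, $\alpha=\sum_jj^4|b_j|$ is finite. For $j\ge1$ let
\[\phi_j(w)=4\binom{j+3}4\int_0^wu^{j-1}(1-u)^3\,du.\]
This polynomial is divisible by $w^j$ and satisfies $\phi_j(1)=1$. Integrating along the segment from $w$ to $1$ gives $|1-\phi_j(w)|\le\binom{j+3}4|1-w|^4\le j^4|1-w|^4$ for $|w|\le1$. Therefore
\[y(t,w)=b_0+\sum_{j\ge1}b_jT_j(t)\phi_j(w)\quad\text{satisfies}\quad|y(t,w)-s(t)|\le\alpha|1-w|^4\]
for $t\in[-1,1]$ and $|w|\le1$. The series converges uniformly, and its coefficient of $w^l$ is a real polynomial in $t$ of degree at most $l$.

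Put $\beta=\sqrt{2\alpha}$. For $t\in[-1,1]^n$ define
\[F(t,w)=e^{-2\beta k(1-w)}\,p\big(y(t_1,w),\dots,y(t_n,w)\big).\]
The coefficient of $w^l$ in $F$ has total degree at most $l$ in $t$. By Lemma~\ref{lem:growth}, the second factor is bounded by $e^{\beta k|1-w|^2}$. On $\T$ we have $|1-w|^2=2\Re(1-w)$, so $|F|\le1$ on $\T$, and hence on the disc.

Choose a constant $\eta\in(0,1)$ with $6\alpha\eta^4+2\beta\eta\le1/20$, and put $r=1-\eta/k$. Write $\mathbf s=(s(t_i))_i$ and $\mathbf y=(y(t_i,r))_i$. These vectors differ by at most $\rho=\alpha\eta^4/k^4$ in each coordinate. By Lemma~\ref{lem:growth}, the function $\zeta\mapsto p(\mathbf s+\zeta(\mathbf y-\mathbf s))-p(\mathbf s)$ is bounded by $e^{\sqrt2}+1<6$ for $|\zeta|\le1/(k^2\rho)$. The Schwarz lemma gives $|p(\mathbf y)-p(\mathbf s)|\le6k^2\rho\le6\alpha\eta^4$. Thus
\[|F(t,r)-p(\mathbf s)|\le6\alpha\eta^4+(1-e^{-2\beta\eta})\le1/20.\]
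Finally, apply Lemma~\ref{lem:trunc} with $N=\lceil3k/\eta\rceil$. It gives a polynomial in $t$ of degree less than $N$ that is within $e^{-3}<1/20$ of $F(t,r)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{th:main}]
Let $p$ be a multilinear approximant of $f$ of least degree. Being multilinear, it is bounded by $1$ on $[-1,1]^n$. Let $q_i$ be an approximant of $g_i$ of least degree, so that $s(q_i)=g_i$ on $\Dom(g_i)$. The polynomial $\widetilde p(q_1(x_1),\dots,q_n(x_n))$ is bounded by $11/10$ on all inputs. On the domain of the composed function, its product with that function is at least $2/3-1/10$. Apply Fact~\ref{fact:amp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rec}]
Let $d_t=\bdeg(h^t)$. Theorem~\ref{th:main} gives $c\,d_td_u\le d_{t+u}\le C\,d_td_u$ for absolute constants $c,C>0$. Applying Fekete's lemma twice, $\beta_h=\lim_td_t^{1/t}$ exists and equals both $\sup_t(cd_t)^{1/t}$ and $\inf_t(Cd_t)^{1/t}$. So $cd_t\le\beta_h^{\,t}\le Cd_t$.
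\end{proof}

\subsection{Proof of the main technical lemma (Lemma~\ref{lem:technical})}\label{sec:technical}

The first two lemmas below make no reference to degree, and we will use them again in Section~\ref{sec:gamma}. In both, $g$ is a non-constant partial function on a finite set $X$. Put $(z_1,z_2,z_3)=(3,-3,3\ii)$. For a triple $\varphi=(\varphi_1,\varphi_2,\varphi_3)$ of complex functions on $X$, define
\[S(\varphi)=\max_{x\in g^{-1}(1),\ y\in g^{-1}(-1)}\ \sum_{j=1}^3\Re\Big[\frac{1+z_j}2\varphi_j(x)+\frac{1-z_j}2\varphi_j(y)\Big].\]
Adding a real constant to one of the $\varphi_j$ adds the same constant to $S(\varphi)$.

\begin{lemma}\label{lem:separate}
Let $K\subseteq\C^X$ be nonempty, convex, compact and closed under conjugation. Suppose that no pair for $g$ has $\nu_z\in K$ for all $|z|\le2$. Then there is a triple $\varphi$ with
\[S(\varphi)<\sum_{j=1}^3\min_{\kappa\in K}\Re\ip{\kappa}{\varphi_j}.\]
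\end{lemma}
\begin{proof}
Suppose a pair had $\nu_{z_1},\nu_{z_2},\nu_{z_3}\in K$. Then also $\nu_{-3\ii}=\ol{\nu_{3\ii}}\in K$. By convexity, $\nu_z\in K$ on the square with vertices $\pm3,\pm3\ii$, which contains the disc $|z|\le2$. This is excluded. So the compact convex set of all triples $(\nu_{z_1},\nu_{z_2},\nu_{z_3})$ is disjoint from $K^3$. Separate the two sets strictly by a real linear functional, and evaluate it on pairs of point masses.
\end{proof}

For complex numbers $a_1,\dots,a_4$ with positive real parts, define the holomorphic function
\begin{equation}\label{eq:Phi}
\Phi(a_1,a_2,a_3,a_4)=\frac{a_2-a_1+(a_3-a_4)/(2\ii)}{\big(\sqrt{a_1}+\sqrt{a_2}+\sqrt{a_3}+\sqrt{a_4}\big)^2}.
\end{equation}

\begin{lemma}\label{lem:ratio}
We have $|\Phi|\le2$. Moreover, suppose that $\varphi_1,\varphi_2,\varphi_3$ have positive real parts and that $S(\varphi)<0$. Then there is a real $c$ with $|c|\le\frac43\max_x\sum_j|\varphi_j(x)|$ such that the function
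\[\Phi\big(\Re\varphi_1,\ \Re\varphi_2,\ \varphi_3+\ii c,\ \ol{\varphi_3}-\ii c\big)\]
is real on $X$, and its product with $g$ is at least $1/56$ on $\Dom(g)$.
\end{lemma}
\begin{proof}
Since $\Re\sqrt{a_j}\ge\sqrt{|a_j|/2}$, the denominator in \eqref{eq:Phi} has modulus at least $\frac12\sum_j|a_j|$. The numerator has modulus at most $\sum_j|a_j|$. Hence $|\Phi|\le2$.

Let $H=\sum_j\Re\varphi_j$ and $B=-\sum_j\Re(z_j\varphi_j)=3(\Re\varphi_2-\Re\varphi_1+\Im\varphi_3)$. The condition $S(\varphi)<0$ says that
\[B(y)+H(y)<B(x)-H(x)\qquad\text{whenever }g(x)=1,\ g(y)=-1.\]
Choose $c$ so that $-3c$ lies strictly between the largest left side and the smallest right side. Then $3|c|\le\max(|B|+H)\le4\max_x\sum_j|\varphi_j(x)|$. Replace $\varphi_3$ by $\varphi_3+\ii c$. This leaves $H$ unchanged and adds $3c$ to $B$, so now $gB>H$ on $\Dom(g)$.

At the point $(\Re\varphi_1,\Re\varphi_2,\varphi_3,\ol{\varphi_3})$ the numerator of $\Phi$ is $B/3$, and the denominator is a positive real number. We use Cauchy--Schwarz and the bound $|\Im\varphi_3|\le H+|B|/3$. On $\Dom(g)$, they show that the denominator is at most
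\[4(\Re\varphi_1+\Re\varphi_2+2|\varphi_3|)\le8(H+|\Im\varphi_3|)\le8(2H+|B|/3)\le56|B|/3.\qedhere\]
\end{proof}

We next describe the linear functionals that are non-negative on $K_r(X)$.

\begin{defi}[Graded functions]
A function $h(x,w)=\sum_{j\ge0}h^{[j]}(x)w^j$, defined for $x\in X$ and holomorphic in $|w|<1$, is \emph{graded} if $h^{[j]}\in V_j$ for every $j$. We write $h^*(x,w)=\ol{h(x,\ol w)}$.
\end{defi}

Graded functions are closed under linear combinations, products and $h\mapsto h^*$. Also, if $a_1,\dots,a_4$ are graded and have positive real parts, then $\Phi(a_1,\dots,a_4)$ is graded. To see this, note that the point $(a_j(x,0))_j$ does not depend on $x$. Expand $\Phi$ in a Taylor series at this point, and use $V_jV_l\subseteq V_{j+l}$.

\begin{lemma}\label{lem:herglotz}
Suppose $\varphi\in\C^X$ satisfies $\Re\ip\kappa\varphi\ge0$ for all $\kappa\in K_r(X)$. Then there is a graded function $h$ with $\Re h\ge0$ and $h(\cdot,r)=\varphi$.
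\end{lemma}
\begin{proof}
Let $E$ be the real vector space of all real functions $\mu_w(x)$ on $X\times\T$ that satisfy \eqref{eq:band}. It contains the constant function $1$. A non-negative element of $E$ has total mass independent of $w$, so it is a non-negative multiple of an orbit. Hence $\mu\mapsto\Re\ip{\mu_r}\varphi$ is a positive functional on $E$. By the M.~Riesz extension theorem, it extends to a positive functional on all real continuous functions on $X\times\T$. So there are finite positive measures $\sigma_x$ on $\T$ with
\[\sum_x\int\mu_\zeta(x)\,d\sigma_x(\zeta)=\Re\ip{\mu_r}\varphi\qquad(\mu\in E).\]

Let $\psi$ be a real function orthogonal to $V_{k-1}$, and let $a$ be a linear combination of $\zeta^{-k},\dots,\zeta^k$. If $a$ is real on $\T$, then $a(\zeta)\psi(x)$ belongs to $E$, and $\ol{a(r)}=a(1/r)$. Therefore
\begin{equation}\label{eq:moments}
\sum_x\psi(x)\int a\,d\sigma_x=\tfrac12\,a(r)\ip\psi\varphi+\tfrac12\,a(1/r)\ip\psi{\ol\varphi}.
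\end{equation}
Both sides are complex linear in $a$, so \eqref{eq:moments} holds without the assumption that $a$ is real. The case $k=0$ gives $\sigma_x(\T)=\Re\varphi(x)$.

Put $\Pi(\zeta)=(\zeta-r)(\zeta^{-1}-r)$, which is positive on $\T$. Consider the Herglotz integral
\[h_0(x,w)=\int\frac{\zeta+w}{\zeta-w}\,\Pi(\zeta)\,d\sigma_x(\zeta).\]
It has non-negative real part. Its coefficient of $w^j$ is $\int\zeta^{-j}\Pi\,d\sigma_x$, multiplied by $2$ if $j\ge1$. The function $\zeta^{-j}\Pi(\zeta)$ has exponents of absolute value at most $j+1$, and it vanishes at $r$ and $1/r$. By \eqref{eq:moments} with $k=j+1$, the coefficient is annihilated by every real $\psi$ orthogonal to $V_j$. So it lies in $V_j$, and $h_0$ is graded.

Finally, $h_0(x,r)=\int a\,d\sigma_x$ for
\[a(\zeta)=(\zeta+r)(\zeta^{-1}-r)=1-r^2+r(\zeta^{-1}-\zeta).\]
Here $a(r)=2(1-r^2)$ and $a(1/r)=0$. By \eqref{eq:moments} with $k=1$, the difference $h_0(\cdot,r)-(1-r^2)\varphi$ is a constant $b$. Since $\Re a=1-r^2$ on $\T$ and $\sigma_x(\T)=\Re\varphi(x)$, we have $\Re b=0$. Take $h=(h_0-b)/(1-r^2)$.
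\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:technical}]
Suppose there is no such pair, and apply Lemma~\ref{lem:separate} with $K=K_r(X)$. All elements of $K$ have total mass $1$. So after subtracting real constants from the $\varphi_j$, we may assume that each of the three minima is $0$ and that $S(\varphi)<0$. Lemma~\ref{lem:herglotz} gives graded functions $h_j$ with $\Re h_j\ge0$ and $h_j(\cdot,r)=\varphi_j$. Add a small positive constant to each $h_j$ and $\varphi_j$, so that $\Re h_j>0$ and still $S(\varphi)<0$.

With $c$ from Lemma~\ref{lem:ratio}, define
\begin{equation}\label{eq:aj}
a_1=\frac{h_1+h_1^*}2,\quad a_2=\frac{h_2+h_2^*}2,\quad a_3=h_3+\ii c,\quad a_4=h_3^*-\ii c,\quad F=\Phi(a_1,a_2,a_3,a_4).
\end{equation}
Then $F$ is graded and $|F|\le2$. Also $F(\cdot,r)$ is real, with $g\,F(\cdot,r)\ge1/56$ on $\Dom(g)$.

Apply Lemma~\ref{lem:trunc} with $N=\lceil d/C_0\rceil$ and take real parts. We obtain a real polynomial $p$ of degree at most $N-1<d/C_0$ with
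\[|p-F(\cdot,r)|\le2r^N\le2e^{-6}<1/112\quad\text{on }X.\]
By Fact~\ref{fact:amp}, $A(p)$ is an approximant of $g$ of degree less than $d$. This contradicts $d\le\bdeg(g)$.
\end{proof}

\section{Composition theorem for small error}

In this section all functions are total and non-constant. For $\varepsilon\le1/3$, the polynomial $(3t-t^3)/2$ reduces an error $\varepsilon$ to at most $\frac53\varepsilon^2\le\varepsilon^{3/2}$. Iterating it a constant number of times gives
\begin{equation}\label{eq:reduce}
\adeg_{\varepsilon^4}(F)=O(\adeg_\varepsilon(F))\qquad(0<\varepsilon\le1/3)
\end{equation}
for every $F$. We also use the standard tensor power of a dual witness (compare \cite{She12}).

\begin{lemma}\label{lem:tensor}
If $1\le k\le\deg(f)$ and $0<\delta\le1/3$, then $\adeg_{(\delta/2)^k}(f\circ g)\ge k\,\adeg_\delta(g)$.
\end{lemma}
\begin{proof}
Some restriction of $f$ to $\deg(f)$ variables has full degree. A function of full degree has a restriction of full degree with one variable fewer. So some restriction $f'$ of $f$ to $k$ variables has full degree. Its top coefficient $\tau$ satisfies $|\tau|\ge2^{-k}$, and $f'\circ g$ is a restriction of $f\circ g$.

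Let $d=\adeg_\delta(g)\ge1$. By linear programming duality, there is a real $\psi$ orthogonal to $V_{d-1}$ with $\|\psi\|_1=1$ and $\ip\psi g>\delta$. Then $\psi^{\otimes k}$ has $\ell_1$ norm $1$ and is orthogonal to all polynomials of degree less than $kd$. Since $\ip\psi1=0$, we have $|\ip{\psi^{\otimes k}}{f'\circ g}|=|\tau|\ip\psi g^k>(\delta/2)^k$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:error}]
Put $D=\adeg_\varepsilon(f\circ g)$ and $k=\min\{\deg(f),\lceil\log_3(1/\varepsilon)\rceil\}$. If $\deg(f)\le\log_3(1/\varepsilon)$, then $k=\deg(f)$ and $\delta^k=\varepsilon$. Otherwise $\delta=1/3$ and $k=\lceil\log_3(1/\varepsilon)\rceil$. In both cases $\varepsilon^2\le\delta^k\le\varepsilon$, and so $(\delta/2)^k\ge\varepsilon^4$. Lemma~\ref{lem:tensor} and \eqref{eq:reduce} give
\begin{equation}\label{eq:k}
D=\Omega(k\,\adeg_\delta(g))\qquad\text{and}\qquad\adeg_\varepsilon(f)=\Omega(k).
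\end{equation}
The second bound is the first one with $g$ replaced by the identity on one bit.

\paragraph{Lower bound.}
If $\deg(f)\le\log_3(1/\varepsilon)$, then $k\ge\adeg_\varepsilon(f)$, and \eqref{eq:k} suffices. Otherwise let $d=\bdeg(g)=\Theta(\adeg_\delta(g))$. By \eqref{eq:k}, $\log(1/\varepsilon)=O(D/d)$. Take $p$ of degree $O(D)$ within $\varepsilon/3$ of $f\circ g$, and apply Lemma~\ref{lem:average} to $p/2$. The average $P$ of $p$ is within $\varepsilon/3$ of $f$ on the cube, and is bounded by $2e^{O(D/d)}$ on the polydisc of radius $2$. By Lemma~\ref{lem:polydisc}, it is within $\varepsilon/3$ of a polynomial of degree $O(D/d+\log(1/\varepsilon))=O(D/d)$. Hence $\adeg_\varepsilon(f)=O(D/d)$.

\paragraph{Upper bound.}
We use Sherstov's power series for the sign function \cite{She13b}. Let $p$ be multilinear, of degree $l=O(\adeg_\varepsilon(f))$, and within $\varepsilon/3$ of $f$. Let $q$ have degree $O(\adeg_\delta(g))$ and be within $\delta^3$ of $g$. Then $|1-q^2|\le\delta/3$. So
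\[y(x,w)=q(x)\big(1-w(1-q(x)^2)/\delta\big)^{-1/2}\]
is holomorphic and bounded by $2$ for $|w|\le1$, and $y(x,\delta)=g(x)$.

Let $F(x,w)=p(y(x_1,w),\dots,y(x_n,w))$. Its coefficient of $w^j$ has degree at most $(l+2j)\deg(q)$. Lemma~\ref{lem:growth} with $\rho=2$ gives $|F|\le2e^{2l}$. Also, $F(\cdot,\delta)$ is within $\varepsilon/3$ of $f\circ g$. Apply Lemma~\ref{lem:trunc} with $r=\delta$ and $N=2l+k+2$. The additional error is at most $2e^{2l}\delta^N\le2\varepsilon/9$. The resulting degree is $O((l+k)\deg(q))$, which is $O(\adeg_\varepsilon(f)\,\adeg_\delta(g))$ by \eqref{eq:k}.
\end{proof}

\section{Composition theorem for the approximate $\gamma_2$ norm}\label{sec:gamma}

Now the input set is a finite product $X=\mathcal A\times\mathcal B$, and functions on $X$ are matrices. Products and functions of matrices are taken \emph{entrywise}, and a scalar denotes a constant matrix. Define
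\[\gamma_2(M)=\max\Big\{\Big|\sum_{a,b}M_{ab}\,u_aU_{ab}v_b\Big|:\ \|u\|_2=\|v\|_2=1,\ \|U\|_{\mathrm{op}}\le1\Big\}.\]
This is the Schur multiplier norm of $M$ (see \cite{LSS08}). It satisfies
\[\|M\|_\infty\le\gamma_2(M)=\gamma_2(\ol M),\qquad\gamma_2(1)=1,\qquad\gamma_2(MM')\le\gamma_2(M)\gamma_2(M'),\]
and it is multiplicative under tensor products. The unit ball of the dual norm $\gamma_2^*$ is the convex hull of the matrices $(u_aU_{ab}v_b)$ above. Hence $\gamma_2^*(\kappa\otimes\kappa')\le\gamma_2^*(\kappa)\gamma_2^*(\kappa')$.

For a partial function $G$ on $X$, let $\Gamma(G)$ be the least $\gamma_2$ norm of an approximant of $G$. For total $G$, Fact~\ref{fact:amp} shows that this is polynomially equivalent to the usual approximate $\gamma_2$ norm. The function $f\circ G$ is a partial function on $\mathcal A^n\times\mathcal B^n$.

We use complex interpolation in finite dimension. Let $\mathcal N_0,\mathcal N_1$ be norms on $\C^X$, and let $0<\theta<1$. The norm $[\mathcal N_0,\mathcal N_1]_\theta$ of $v$ is the infimum of
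\[\max\Big\{\sup_{\Re\zeta=0}\mathcal N_0(q(\zeta)),\ \sup_{\Re\zeta=1}\mathcal N_1(q(\zeta))\Big\}\]
over bounded continuous functions $q$ on the strip $0\le\Re\zeta\le1$ that are holomorphic inside and have $q(\theta)=v$.

\begin{theorem}[Calder\'on; see {\cite[Corollary 4.5.2]{BL76}}]\label{th:calderon}
The dual of the norm $[\mathcal N_0,\mathcal N_1]_\theta$ is $[\mathcal N_0^*,\mathcal N_1^*]_\theta$, with equality of norms.
\end{theorem}

The following lemma takes the place of Lemma~\ref{lem:technical}.

\begin{lemma}\label{lem:gammapair}
There is a constant $C_2$ with the following property. Let $G$ be non-constant, let $0<\theta<1$ and $0<\eta\le1$, and suppose that
\[\ln\Gamma(G)>C_2\big(1/\theta+\ln\ln(6/\eta)\big).\]
Then there is a pair for $G$ with $[\ell_1,\gamma_2^*]_\theta(\nu_z)\le1+\eta$ for all $|z|\le2$.
\end{lemma}

\subsection{Proof of Theorem~\ref{th:gamma}}

Put $\eta=c_1k/(2n)$, with $c_1$ from Lemma~\ref{lem:polydisc}, and put $\theta=2C_2/\ln\Gamma(G)$. Since $k\le n$, we have $\eta\le1$ and $\ln\ln(4n/k)\ge\ln\ln4>0$. Hence $\ln\ln(6/\eta)=O(\ln\ln(4n/k))$. If the constant $C$ in the theorem is large enough, then $\theta<1$ and the hypothesis of Lemma~\ref{lem:gammapair} holds. (The function $G$ is non-constant because $\Gamma(G)>1$.)

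Take the pair from that lemma. Let $M$ be an approximant of $f\circ G$ of least $\gamma_2$ norm, and put $P(z)=\ip{\bigotimes_i\nu_{z_i}}M$. As in Section~\ref{sec:main}, $P$ is an approximant of $f$.

Fix $z$ with $\max_i|z_i|\le2$, and fix $\eta'>\eta$. Choose functions $q_i$ on the strip with $q_i(\theta)=\nu_{z_i}$, with $\ell_1$ norm at most $1+\eta'$ on the left edge, and with $\gamma_2^*$ norm at most $1+\eta'$ on the right edge. The function $\ip{\bigotimes_iq_i(\zeta)}M$ is bounded by $(1+\eta')^n$ on the left edge and by $(1+\eta')^n\gamma_2(M)$ on the right edge. Applying the three lines theorem and letting $\eta'\to\eta$ gives
\[|P(z)|\le e^{\eta n}\,\Gamma(f\circ G)^\theta.\]
By Lemma~\ref{lem:polydisc}, $c_1k\le c_1k/2+\theta\ln\Gamma(f\circ G)$. This is the claimed lower bound.

For tightness, let $p$ be a multilinear approximant of $f$ of degree $k$. Lemma~\ref{lem:robust} gives $\widetilde p$ of degree at most $l$, where $k\le l=O(k)$. By Lemma~\ref{lem:growth} and Cauchy's estimates, each coefficient of $\widetilde p$ is at most $2^{O(l)}$ in absolute value. There are at most $\binom{n+l}l\le(2en/k)^l$ monomials. Substitute an optimal approximant of $G$ on the $i$th block for the $i$th variable. Each monomial then has $\gamma_2$ norm at most $\Gamma(G)^l$. Fact~\ref{fact:amp} gives
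\[\ln\Gamma(f\circ G)=O\big(k\,(\ln\Gamma(G)+\ln(4n/k))\big).\tag*{\qed}\]

\subsection{Proof of Lemma~\ref{lem:gammapair}}

We first bound the $\gamma_2$ norm of the quotient \eqref{eq:Phi}.

\begin{claim}\label{cl:calculus}
Let $0<\delta<1$. For $j=1,\dots,4$, let $a_j=\tau_j+b_j$, where $\tau_j$ is a scalar and $b_j$ is a matrix. Suppose $\gamma_2(b_j)\le\Re\tau_j-\delta$ and $\gamma_2(a_j)\le8$. Then $\gamma_2(\Phi(a_1,\dots,a_4))\le3(5+\ln(1/\delta))$.
\end{claim}
\begin{proof}
Every entry of $a_j$ has real part at least $\delta$. For $u\ge0$, the exponential series gives $\gamma_2(e^{-ua_j})\le e^{-u\Re\tau_j+u\gamma_2(b_j)}\le e^{-u\delta}$.

Let $\rho_t(u)=\frac t{2\sqrt\pi}u^{-3/2}e^{-t^2/(4u)}$. For $t>0$ and $\Re a>0$, the classical subordination formula and an integration by parts give
\[e^{-t\sqrt a}=\int_0^\infty\rho_t(u)e^{-ua}\,du,\qquad a\,e^{-t\sqrt a}=\int_0^\infty\rho_t'(u)e^{-ua}\,du.\]
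The function $\rho_t$ is unimodal, with maximum $\rho_t(t^2/6)<1/t^2$. So $\int|\rho_t'|\le2/t^2$. Applying the two formulas entrywise, we get
\[\gamma_2\big(e^{-t\sqrt{a_j}}\big)\le e^{-t\sqrt\delta},\qquad\gamma_2\big(a_je^{-t\sqrt{a_j}}\big)\le\min\{8,2/t^2\}.\]
Now write $\big(\sum_j\sqrt{a_j}\big)^{-2}=\int_0^\infty t\prod_je^{-t\sqrt{a_j}}\,dt$. The coefficients of the $a_j$ in the numerator of $\Phi$ have absolute values summing to $3$. Therefore
\[\gamma_2(\Phi(a_1,\dots,a_4))\le3\int_0^\infty t\min\{8,2/t^2\}\,e^{-t\sqrt\delta}\,dt\le3\big(4+\ln(1/\delta)+1\big),\]
where we split the integral at $t=1$ and $t=1/\sqrt\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gammapair}]
Suppose there is no such pair. Let $K$ be the ball of radius $1+\eta$ in the norm $[\ell_1,\gamma_2^*]_\theta$. It is closed under conjugation, as the map $q\mapsto q^*$ with $q^*(\zeta)=\ol{q(\ol\zeta)}$ shows. Lemma~\ref{lem:separate} and Theorem~\ref{th:calderon} give a triple $\varphi$ with
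\[S(\varphi)<-(1+\eta)(t_1+t_2+t_3),\qquad\text{where }t_j=[\ell_\infty,\gamma_2]_\theta(\varphi_j).\]
The triple is nonzero, so we may scale it to have $t_1+t_2+t_3=1$.

Put $\delta=\eta/6$. Choose $q_j$ on the strip with $q_j(\theta)=\varphi_j$, with $\ell_\infty$ norm at most $t_j+\delta$ on the left edge, and with $\gamma_2$ norm at most $t_j+\delta$ on the right edge. By the maximum principle, every entry of $q_j$ is bounded by $t_j+\delta$ on the whole strip. So $h_j=q_j+t_j+2\delta$ has $\Re h_j\ge\delta$, and
\[S\big(h_1(\theta),h_2(\theta),h_3(\theta)\big)<-(1+\eta)+1+6\delta=0.\]
Apply Lemma~\ref{lem:ratio} to this triple. It gives $c$ with $|c|\le\frac43(2+9\delta)<5$. Define $a_1,\dots,a_4$ and $F$ on the strip by \eqref{eq:aj}. Then $|F|\le2$ everywhere, $F(\theta)$ is real, and $G\,F(\theta)\ge1/56$ on $\Dom(G)$.

On the right edge, each $a_j$ satisfies the hypotheses of Claim~\ref{cl:calculus}. Indeed, its scalar part is $t_1+2\delta$, $t_2+2\delta$ or $t_3+2\delta\pm\ii c$. The remainder has $\gamma_2$ norm at most $t_1+\delta$, $t_2+\delta$ or $t_3+\delta$ respectively. So $\gamma_2(F(\zeta))\le3(5+\ln(1/\delta))$ when $\Re\zeta=1$.

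Let $\omega$ be the harmonic measure of the strip at $\theta$, a probability measure on the two edges. Then
\[F(\theta)=\int e^{6(\zeta-\theta)/\theta}F(\zeta)\,d\omega(\zeta).\]
The left edge contributes at most $2e^{-6}<1/112$ to each entry. Let $M$ be the real part of the contribution of the right edge. Then $M$ is within $1/112$ of $F(\theta)$, and $\gamma_2(M)\le3e^{6/\theta}(5+\ln(1/\delta))$. By Fact~\ref{fact:amp}, $A(M)$ is an approximant of $G$. Its $\gamma_2$ norm is $O(\max\{1,\gamma_2(M)\}^{C_0})$. Thus $\ln\Gamma(G)=O(1/\theta+\ln\ln(6/\eta))$, which is a contradiction if $C_2$ is large enough.
\end{proof}

\section{Conclusion}

Bounded approximate degree composes for all partial functions. Our results leave three related questions. First, the two bounds in Theorem~\ref{th:main} match only when the inner functions have comparable complexity.

\begin{openq}
Give the $i$th variable of $f$ the weight $\bdeg(g_i)$. Is $\bdeg(f\circ(g_1,\dots,g_n))$ within a constant factor of the least weighted degree of an approximant of $f$?
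\end{openq}

Second, the dependence on $n$ in the hypothesis of Theorem~\ref{th:gamma} comes from the logarithm in Claim~\ref{cl:calculus}.

\begin{openq}
Does the lower bound in Theorem~\ref{th:gamma} hold whenever $\Gamma(G)$ exceeds an absolute constant?
\end{openq}

Third, Corollary~\ref{cor:rec} loses nothing with the depth when one function is iterated. For a chain of different functions, Theorem~\ref{th:main} may lose a constant factor at every level.

\begin{openq}
Is $\beta_{f\circ g}=\beta_f\,\beta_g$ for all non-constant $f$ and $g$?
\end{openq}

A positive answer would give an exactly multiplicative measure that characterizes bounded approximate degree up to a constant factor.

\end{document}
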